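\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\eps}{{\varepsilon}}

\begin{document}

\title{Smooth rigidity of Lorenz attractors and regularity of the stable foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the smooth rigidity problem for Lorenz attractors with a $C^1$ stable bundle, and more generally for three-dimensional singular hyperbolic attractors with an equilibrium, a $C^1$ stable bundle and dense weak stable leaves. If the stable foliation is not $C^\infty$, then every time-preserving topological conjugacy onto another such attractor extends to a $C^\infty$ conjugacy between the entire basins. If the foliation is $C^\infty$, then rigidity fails.
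For the Lorenz equations, we show that the first alternative holds on an open and dense set of parameters near the classical ones. For these parameters, the marked periods of the closed orbits determine the flow on the basin up to smooth conjugacy, and hence determine the parameters.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with deciding when a Lorenz attractor is determined, as a smooth dynamical system, by the periods of its closed orbits. The main example is the family of Lorenz equations~\cite{Lorenz}
\begin{align}\label{eq:lorenz}
\dot x_1&=\sigma(x_2-x_1)\nonumber\\
\dot x_2&=\rho x_1-x_2-x_1x_3\\
\dot x_3&=x_1x_2-\beta x_3\nonumber
\end{align}
with $(\sigma,\rho,\beta)$ near the classical values $(10,28,\frac83)$. We show that the answer is governed by the stable foliation: \emph{rigidity holds if and only if this foliation fails to be $C^\infty$.}

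More precisely, consider a singular hyperbolic attractor of a three-dimensional $C^\infty$ flow that has an equilibrium, a $C^1$ stable bundle and dense weak stable leaves. The last condition holds for Lorenz attractors, and for all singular hyperbolic attractors without saddle connections. Our main result is the following dichotomy (Theorem~\ref{th:main}). If the stable bundle is not $C^\infty$, then every homeomorphism conjugating the flow on the attractor to the flow on another such attractor extends to a $C^\infty$ conjugacy between the basins, equilibria included. In particular, the homeomorphism preserves the physical measure, the Lyapunov exponents, the Hausdorff dimension and the eigenvalues at the equilibria. If the stable bundle is $C^\infty$, then there are arbitrarily small perturbations that are conjugate but not $C^1$ conjugate.

The rigid case is open and dense among vector fields near the classical Lorenz equations (Proposition~\ref{p:generic}). It is also open and dense among nearby parameters in the family~\eqref{eq:lorenz} itself (Theorem~\ref{th:lorenz}). For such parameters, the marked periods of the closed orbits determine $\sigma$, $\rho$ and $\beta$ (Corollary~\ref{cor:lorenz}).

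Geometric Lorenz attractors were classified up to orbit equivalence in~\cite{GW,Williams}, and Tucker~\cite{Tucker} proved that the geometric model describes the classical equations. Our starting point is the work of Ara\'ujo and Melbourne~\cite{AM17}. They construct the stable foliation on a neighborhood of the attractor and show that it is $C^1$ under a dissipativity condition, and at least $C^{1.278}$ at the classical parameters. This regularity underlies the mixing rates in~\cite{AM16,AMV}. Their estimates are lower bounds, and do not say whether the foliation is $C^\infty$, as it is in the simplest geometric models.

The rigidity results known to us all concern uniformly hyperbolic flows. In dimension three, conjugacies are smooth for contact Anosov flows~\cite{FO}, for contact Axiom~A flows in the Whitney sense~\cite{FL}, and for volume-preserving Anosov flows other than constant suspensions~\cite{GRH}. The closest work is that of Gogolev, Leguil and Rodriguez Hertz~\cite{GLRH}, who prove local rigidity for generic dissipative Anosov flows. However, flows with a $C^1$ strong foliation are an exceptional case in their main theorem, and by~\cite{AM17} the Lorenz equations have this property robustly. For Anosov flows with $C^1$ stable foliations, smoothness of conjugacies in the unstable direction is studied in~\cite{GLRH,GuShi}. Gu and Shi~\cite{GuShi} show that the stable direction is then always flexible among $C^{1+\text{H\"older}}$ flows. Among $C^\infty$ flows, we find that flexibility requires a $C^\infty$ foliation.

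We do not treat attractors whose stable bundle is only H\"older, and we do not decide which alternative holds at the single parameter value $(10,28,\frac83)$.

Section~\ref{sec:setting} describes the class of attractors. In Section~\ref{sec:reg}, we prove a regularity theorem for equivariant maps, which needs no local product structure and no nonresonance conditions. It is applied to the stable bundle in Section~\ref{sec:fol}, and to conjugacies in Section~\ref{sec:rigid}. Section~\ref{sec:lorenz} deals with periods and with the Lorenz equations.

\section{Singular hyperbolic attractors}\label{sec:setting}

In this section, we fix notation and introduce our standing hypotheses. Smooth means $C^\infty$. Let $G$ be a smooth vector field on a closed Riemannian $3$-manifold $M$, with flow $X_t$. A compact set $\Lambda$ is an \emph{attractor} if $\Lambda=\bigcap_{t\ge0}X_t(U_0)$ for some positively invariant neighborhood $U_0$, and some orbit is dense in $\Lambda$ in both directions of time. Its \emph{basin} is $\cB=\bigcup_{t\ge0}X_{-t}(U_0)$. We write $\Lambda^*$ for $\Lambda$ with the equilibria removed.

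\begin{definition}
An attractor $\Lambda$, not a single orbit, is \emph{singular hyperbolic} if its equilibria are hyperbolic and there is a dominated splitting $T_\Lambda M=E^s\oplus E^{cu}$ such that $DX_t$ uniformly contracts the lines $E^s$ and uniformly expands area in the planes $E^{cu}$.
\end{definition}

We use the following known facts. Each equilibrium in $\Lambda$ has a one-dimensional unstable manifold, whose two branches are called \emph{separatrices}, and its stable manifold meets $\Lambda^*$; see~\cite[Section~2]{AM19}. The attractor contains a closed orbit~\cite{BM}. Each closed orbit is a saddle, and its unstable manifold is an immersed surface in $\Lambda$ tangent to $E^{cu}$.

By~\cite[Proposition~3.2, Theorem~4.2]{AM17}, $E^s$ extends to a continuous invariant contracting line field near $\Lambda$, and hence on $\cB$. It is tangent to an invariant topological foliation whose leaves are smooth, uniformly on compact sets. The extension is obtained from a cone field, so it depends continuously on $G$. Regularity of $E^s$ always refers to this extension. We write $W^s_w$ for the global leaf through $w$, and $W^{cs}_w=\bigcup_{t\in\R}X_t(W^s_w)$ for the \emph{weak stable leaf}.

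The leaves carry the usual invariant affine structure of a one-dimensional contracting foliation~\cite{KL}. Put $\theta_t(w)=\|DX_t|E^s_w\|$ and define $\iota_w:\R\to W^s_w$ by the arclength integral
\[
\iota_w^{-1}(v)=\int_w^v\lim_{t\to\infty}\frac{\theta_t(v')}{\theta_t(w)}\,dv'.
\]
Up to choices of orientation, which we suppress,
\begin{equation}\label{eq:affine}
X_t(\iota_w(\eta))=\iota_{X_tw}(\theta_t(w)\eta).
\end{equation}
The curves $\iota_w$ depend continuously on $w$ in the $C^\infty$ topology on compact intervals, and $\iota_v^{-1}\circ\iota_w$ is affine for $v\in W^s_w$.

\begin{definition}
A singular hyperbolic attractor $\Lambda$ is \emph{admissible} if it contains an equilibrium, $E^s$ is $C^1$, and
\begin{equation}\label{eq:min}
\Lambda\subset\overline{W^{cs}_w}\quad\text{for all $w\in\Lambda^*$.}
\end{equation}
\end{definition}

By~\cite[Theorem~5.2]{AM17} and its proof, $E^s$ is $C^1$ whenever $\operatorname{div}G<0$ on $\Lambda$ and the eigenvalues $\lambda_1<\lambda_2<\lambda_3$ at each equilibrium satisfy $\lambda_1-\lambda_2+\lambda_3<0$.

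\begin{definition}\label{def:lorenz}
A singular hyperbolic attractor $\Lambda$ with exactly one equilibrium is a \emph{Lorenz attractor} if there is a rectangular cross-section $\Sigma\subset\cB$, fibered by arcs of weak stable leaves with projection $\Pi$ onto a transverse interval, such that:
\begin{itemize}
\item each orbit in $\Lambda^*$ meets $\Sigma$, only at interior points, and $\Pi(\Lambda\cap\Sigma)=[-1,1]$;
\item the fiber over $0$ flows directly to the equilibrium, and on the other fibers over $[-1,1]$ the first return map $F$ is defined and covers a map $\bar F:[-1,1]\setminus\{0\}\to(-1,1)$;
\item $\bar F$ has two increasing, uniformly expanding branches with $\bar F(0^\pm)=\mp1$, and the iterates of any open interval cover $(-1,1)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{p:min}
Condition~\eqref{eq:min} holds for Lorenz attractors. It also holds for every singular hyperbolic attractor in which no separatrix converges in forward time to an equilibrium or a closed orbit, and hence whenever $G$ is Kupka--Smale.
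\end{proposition}

\begin{proof}
In a Lorenz attractor, the orbit of $w\in\Lambda^*$ meets $\Sigma$ over a point of $(-1,1)$. The iterated preimages of this point are dense, and the fibers over them lie in $W^{cs}_w$. This gives~\eqref{eq:min}.

For the second statement, we use the global Poincar\'e map of~\cite{APPV}; see also~\cite[Sections~3, 4 and~7]{AM19}. There are a time $T_1$ and a finite union $\Xi$ of cross-sections, fibered by weak stable arcs over a finite union of intervals, with two properties. First, each half-orbit in $\Lambda$ that does not converge to an equilibrium crosses the interior of $\Xi$. Second, the map $F$ on $\Lambda\cap\Xi$ given by the first visit to $\Xi$ after time $T_1$ covers an interval map $\bar F$ which, off a finite set $S$, is continuous, locally injective and length increasing.

Let $V\subset\cB$ be an open set meeting $\Lambda$, and let $\Omega_V$ be the union of the weak stable leaves that meet $V$. We must show that $\Lambda^*\subset\Omega_V$. The projection $J$ of $\Omega_V\cap\Xi$ is open and $\bar F(J\setminus S)\subset J$. For small $\eps$, the union $J'$ of the components of $J$ of length at least $\eps$ is also forward invariant. Indeed, a component missing $S$ maps into a longer one, and the images of the remaining components lie in finitely many components. The set $\overline{J'}\setminus J$ is finite.

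By contraction of the leaves, a forward orbit that meets one fiber infinitely often converges to a closed orbit, and a backward orbit that does so is itself closed. Hence we can choose $w\in\Lambda\cap\Xi$ with dense forward orbit avoiding the fibers over $S$. Then $w\in\Omega_V$, and for small $\eps$ the $F$-orbit of $w$ lies over $J'$.

Suppose that $v\in\Lambda^*\setminus\Omega_V$. We may assume that $v$ is not periodic, since by transitivity the stable manifold of a closed orbit contains other points of $\Lambda$. Consider a segment of the orbit of $v$ that crosses the interior of $\Xi$ more than $T_1$ after its start. It is a limit of segments of the forward orbit of $w$, each containing a point $F^nw$. So it meets a fiber over $\overline{J'}\setminus J$. Thus each half-orbit of $v$ converges to an equilibrium or meets one fiber infinitely often. Therefore $v$ lies on a separatrix of the excluded kind.
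\end{proof}

From now on, $\Lambda$ is admissible. Fix any closed orbit $\gamma\subset\Lambda$ and a point $p\in\gamma$. Let $W=W^u(\gamma)$, with its topology as a surface, and put
\[
\Omega=\textstyle\bigcup_{w\in W}W^s_w.
\]
If $v\in W\cap W^s_w$, then sliding along leaves defines a $C^1$ map $\pi$ from a neighborhood of $w$ in $M$ to a neighborhood of $v$ in $W$. We call $\pi$ a \emph{stable projection}. It commutes with $X_t$ for small $t$.

\begin{lemma}\label{lem:Omega}
\begin{itemize}
\item[(a)] The set $\Omega$ is open and invariant. It contains $\Lambda^*$ and every point of $\cB$ outside the stable manifolds of the equilibria. In particular, it is dense in $\cB$.
\item[(b)] $W$ is dense in $\Lambda$, and $W\cap W^{cs}_w$ is dense in $W$ for every $w\in\Lambda^*$.
\item[(c)] Each stable leaf in $\Omega$ meets $W$ in infinitely many points.
\end{itemize}
\end{lemma}

\begin{proof}
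The leaves through an open piece of $W$ fill an open set that meets $\Lambda$. By~\eqref{eq:min}, every such piece meets $W^{cs}_w$ for all $w\in\Lambda^*$. So $\Omega$ is open and contains $\Lambda^*$. A forward orbit in $\cB$ that does not converge to an equilibrium accumulates on $\Lambda^*$, and (a) follows. A dense forward orbit in $\Lambda$ is asymptotic to an orbit in $W$, which completes (b). By (b), $\gamma$ has a homoclinic orbit, necessarily transverse. By the inclination lemma, each disk in $W$ is a $C^1$ limit of other disks in $W$, giving (c).
\end{proof}

\section{Smoothness of equivariant maps}\label{sec:reg}

In this section, we show that an equivariant map which is smooth on the single surface $W$, and well behaved on stable leaves, is smooth on the whole basin.

\begin{theorem}\label{th:reg}
Let $Y_t$ be a smooth flow on a closed manifold $M'\subset\R^d$, and let $u:\Omega\cup\Lambda\to M'$ satisfy $u\circ X_t=Y_t\circ u$. Suppose that $u|_\Omega$ and $u|_\Lambda$ are continuous and that $u|_W$ is smooth. Suppose also that there exists $c>0$ such that for every $j\ge1$,
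\begin{equation}\label{eq:leaf}
\big|\partial_\eta^j\,u(X_t\iota_w(\eta))\big|=O(e^{-cjt})\quad\text{as $t\to\infty$},
\end{equation}
locally uniformly in $(w,\eta)\in\Omega\times\R$. Then $u$ extends to a smooth map $\cB\to M'$.
\end{theorem}

Extend the generator of $Y_t$ to a compactly supported vector field on $\R^d$. There exists $R>0$ such that the derivatives of order $j\ge1$ of $X_{\pm t}$ and $Y_{\pm t}$ are $O(e^{Rjt})$. Decreasing $c$, we may assume that $\theta_t=O(e^{-ct})$ on compact subsets of $\cB$.

\subsection{Smoothness on $\Omega$}

We use polynomial interpolation in the spirit of Journ\'e~\cite{Journe}. There is no transverse foliation here, and a point of $\Omega$ need not be close to $W$. So we interpolate after flowing for a long time, in a very thin box.

\begin{lemma}\label{lem:interior}
The map $u$ is smooth on $\Omega$.
\end{lemma}

\begin{proof}
Fix $w_0\in\Omega$ and $k\ge1$. We show that, in a chart at $w_0$, the $k$th finite differences satisfy
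\begin{equation}\label{eq:diff}
|\Delta^k_\xi u(w)|\le C|\xi|^{k/2}
\end{equation}
for $w$ near $w_0$ and $\xi$ small. This implies that $u$ is $C^m$ near $w_0$ for $m<k/2$; see~\cite[Section~2.5.12]{Triebel}.

Put $B=8R+2$ and choose an integer $N$ with $cN/3\ge Bk+R$. We may replace $w_0$ by a point on its forward orbit. So by Lemma~\ref{lem:Omega}(c), there are disks $\Gamma_1,\dots,\Gamma_N\subset W$ that meet $\iota_w([-\frac12,\frac12])$ at uniformly separated points for all $w$ near $w_0$. Below, $t$ is large and constants are independent of $t$ and $w$. Set
\[
\theta=\theta_t(w),\qquad \delta=e^{-ct/3},\qquad \ell=e^{-(6R+1)t}.
\]
Choose coordinates $(x,y)\in\R^2\times\R$ at $X_tw$, of uniform size and uniformly smooth, in which $\iota_{X_tw}(y)=(0,y)$. We work in the rescaled coordinates $(\zeta,\eta)=(x/\ell,y/\theta)$.

\vspace{1ex}\noindent\emph{Step 1: the disks.}
The map $g=x\circ X_t|_{\Gamma_i}$ has derivatives of order $j$ of size $O(e^{Rjt})$. At the point where $\Gamma_i$ meets the leaf of $w$, we have $g=0$ and $\|Dg^{-1}\|=O(e^{Rt})$, since $E^s$ is invariant and transverse to $\Gamma_i$. By the inverse function theorem, $g^{-1}$ is defined on a ball of radius $C^{-1}e^{-4Rt}$, where its derivatives of order $j$ are $O(e^{4Rjt})$. Also $\theta^{-1}=O(e^{Rt})$. Hence $X_t\Gamma_i$ contains a graph $\eta=\eta_i(\zeta)$, $|\zeta|\le2$, and the derivatives of order $j\ge1$ of $\eta_i(\zeta)$ and of $u(\zeta,\eta_i(\zeta))$ are $O(e^{-jt})$. By~\eqref{eq:affine}, the numbers $\eta_i(0)\in[-\frac12,\frac12]$ are uniformly separated.

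For each $\zeta$, form the Lagrange polynomial in $\eta$ that interpolates $u$ at the nodes $\eta_i(\zeta)$. Its coefficients also have derivatives of order $j\ge1$ of size $O(e^{-jt})$. Replacing them by Taylor polynomials of a large fixed degree, we obtain
\[
P(\zeta,\eta)=\sum_{i=0}^{N-1}P_i(\zeta)\eta^i\quad\text{with}\quad |u-P|\le C\delta^N\ \text{on the $N$ graphs}.
\]
Let $K=\max_i\delta^{-i}\sup_{|\zeta|\le1}|P_i(\zeta)|$. As the degree is fixed, $P_i$ and all its derivatives are $O(K\delta^i)$ for $|\zeta|\le2$. The main point is to bound $K$.

\vspace{1ex}\noindent\emph{Step 2: the leaves.}
Let $|\zeta_0|\le1$. In the unscaled chart, the leaf through $(\ell\zeta_0,0)$ is a uniformly smooth graph $x=\chi(y)$. Since $E^s$ is Lipschitz and vertical on $\{x=0\}$, we have $|\chi'|\le C|\chi|$ and so $|\chi|\le C\ell$. Interpolating with the bounds on high derivatives gives $\|\chi\|_{C^N}\le C_\eps\ell^{1-\eps}$ for every $\eps>0$. Choose $\eps$ so that $\ell^\eps=\delta$. In rescaled coordinates, the leaf is then a graph $\zeta=\Phi(\eta)$, $|\eta|\le1$, with
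\begin{equation}\label{eq:Phi}
|\Phi^{(j)}|\le C\theta^j\delta^{-1}\le C\delta^{2j},\quad 1\le j\le N.
\end{equation}

Let $X_tw'$ be the base point $(\zeta_0,0)$. The orbits of $w$ and $w'$ are $O(e^{-t})$ apart up to time $t$, so $\theta_t(w')$ is comparable to $\theta$. By~\eqref{eq:affine}, the point $(\Phi(\eta),\eta)$ equals $X_t\iota_{w'}(\alpha(\eta))$, where $\alpha(\eta)=(y\circ\iota_{X_tw'})^{-1}(\theta\eta)/\theta_t(w')$. Thus $\alpha$ is bounded and $|\alpha^{(j)}|\le C\theta^{j-1}$. By~\eqref{eq:leaf}, the function $U(\eta)=u(\Phi(\eta),\eta)$ satisfies
\begin{equation}\label{eq:U}
|U^{(j)}|\le C\delta^j,\quad 0\le j\le N.
\end{equation}

\vspace{1ex}\noindent\emph{Step 3: comparison on a leaf.}
Put $Q(\eta)=P(\Phi(\eta),\eta)$. By~\eqref{eq:Phi}, the derivative of order $m\le N$ of $P_i\circ\Phi$ is $O(K\delta^{i+2m})$. The Leibniz rule gives
\[
Q^{(j)}(0)=j!\,P_j(\zeta_0)+O(K\delta^{j+1})\ \ \text{for $j<N$},\qquad |Q^{(N)}|\le CK\delta^{N+1}.
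\]
The leaf crosses the $N$ graphs at uniformly separated values of $\eta$, and there $|Q-U|\le C\delta^N$. The $C^N$ norm of a function on $[-1,1]$ is controlled by its $N$th derivative and its values at $N$ separated points. Hence
\begin{equation}\label{eq:QU}
\|Q-U\|_{C^N}\le C(1+K\delta)\delta^N.
\end{equation}
Combined with~\eqref{eq:U}, this yields $|P_j(\zeta_0)|\le C(1+K\delta)\delta^j$ for $j<N$. Since $\zeta_0$ is arbitrary, $K\le C(1+K\delta)$, so $K$ is bounded for large $t$. The leaves considered cover the box $\{|\zeta|\le\frac12,\ |\eta|\le1\}$. So by~\eqref{eq:QU}, $|u-P|\le C\delta^N$ on this box.

\vspace{1ex}\noindent\emph{Step 4: return to time zero.}
The ball of radius $e^{-Bt}$ about $w$ is mapped into the box by $X_t$. On this ball, define $\hat u=Y_{-t}\circ P\circ(\zeta,\eta)\circ X_t$. Then
\[
|u-\hat u|\le Ce^{Rt}\delta^N\le Ce^{-Bkt},\qquad |D^k\hat u|\le Ce^{Bkt}.
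\]
Given a small $\xi$, choose $t$ so that $|\xi|=e^{-2Bt}$. Then~\eqref{eq:diff} follows.
\end{proof}

\subsection{Extension across the equilibria}

The next lemma is used here and again in Section~\ref{sec:rigid}. A sequence is \emph{bounded in $C^\infty$} if it is bounded in every $C^k$ norm.

\begin{lemma}\label{lem:1D}
Let $I=[-r,r]$, and let $\psi_n:I\to I$ be bounded in $C^\infty$ with $\psi_n(0)=0$ and $|\psi_n'|\le\tau<1$. Let $g_n:I\to\R^d$ be smooth maps with
\[
g_{n+1}(x)=F_n\big(x,g_n(\psi_nx)\big).
\]
Then $g_n$ is bounded in $C^\infty$ in each of the following cases.
\begin{itemize}
\item[(a)] $g_n$ converges uniformly, and $F_n$ is bounded in $C^\infty$ on the product of $I$ with a ball containing the values of all the $g_n$.
\item[(b)] $g_n$ is uniformly bounded on compact subsets of $I\setminus\{0\}$, and $F_n(x,\cdot)$ is affine with coefficients bounded in $C^\infty(I)$.
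\end{itemize}
\end{lemma}

\begin{proof}
Take any $k$ so large that $\tau^k\sup_n\|\partial_gF_n\|\le\frac14$. Let $J=[-\eps,\eps]$ with $\eps\le1$. Write $|\cdot|_J$ for the supremum on $J$ and put $M_n=|g_n^{(k)}|_J$. Since $\psi_nJ\subset J$, the chain rule gives
\[
M_{n+1}\le\tfrac14M_n+C+CS_n,
\]
where $C$ is independent of $\eps$ and $n$, and $S_n$ collects lower order terms.

In case (a), $S_n$ is a sum of products $\prod_i|g_n^{(j_i)}|_J$ with $1\le j_i<k$ and $\sum j_i\le k$. Let $\omega$ bound the oscillation of all the $g_n$ on $J$, chosen so that $\omega\to0$ as $\eps\to0$. For $\omega\le1$, the Landau--Kolmogorov inequality gives
$|g_n^{(j)}|_J\le C\omega^{1-j/k}(M_n+\eps^{-k})^{j/k}$. Hence $S_n\le C\omega^{1/k}(M_n+\eps^{-k})$.

In case (b), $S_n=\sum_{j<k}|g_n^{(j)}|_J$. The Taylor polynomial of $g_n$ of degree $k-1$ at $0$ is bounded by $C_\eps+\eps^kM_n$ on $[\eps/2,\eps]$. So its $j$th derivative is bounded by $C\eps^{-j}(C_\eps+\eps^kM_n)$ on $J$. Hence $S_n\le C\eps M_n+C_\eps$.

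In both cases, $M_{n+1}\le\frac12M_n+C_\eps$ for small $\eps$, so $g_n$ is bounded in $C^k(J)$. A fixed number of the maps $\psi_n$ carries $I$ into $J$, and the recurrence then gives a bound in $C^k(I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:reg}]
By Lemmas~\ref{lem:Omega}(a) and~\ref{lem:interior}, it suffices to extend $u$ smoothly to a neighborhood of each equilibrium $w_*$. The flow then spreads the extension along $W^s(w_*)$, consistently because $\Omega$ is dense.

Choose coordinates $(x,v)\in\R\times\R^2$ at $w_*$ in which the local unstable and stable manifolds are $\{v=0\}$ and $\{x=0\}$. Fix $f=X_T$ and $Q=\{|x|\le r,\ |v|\le r\}$ so that on $Q$ the map $f$ at least doubles $|x|$ and at least halves $|v|$. The points $(x,0)$ with $x\neq0$ lie in $\Lambda^*\subset\Omega$.

By Lemma~\ref{lem:Omega}(b), some arc in $W$ crosses $W^s(w_*)$ transversally. By the inclination lemma, its high iterates contain graphs $\gamma_n(x)=(x,v_n(x))$, $|x|\le r$, with $v_n\to0$ in $C^\infty$. Moreover $f^{-1}\circ\gamma_{n+1}=\gamma_n\circ\psi_n$, with $\psi_n$ as in Lemma~\ref{lem:1D}.

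We claim that $(D^ku)\circ\gamma_n$ is bounded in $C^\infty$ for every $k$. The maps $u\circ\gamma_n$ converge uniformly, since the curves lie in $\Lambda$. As $u=Y_T\circ u\circ f^{-1}$, Lemma~\ref{lem:1D}(a) gives the case $k=0$. For $k\ge1$, differentiating this identity $k$ times gives an affine recurrence for $(D^ku)\circ\gamma_n$. Its coefficients involve only lower derivatives of $u$, so they are bounded in $C^\infty$ by induction. The sequence is bounded on compact subsets of $\{x\ne0\}$ by Lemma~\ref{lem:interior}. So Lemma~\ref{lem:1D}(b) proves the claim.

Letting $n\to\infty$, we see that each map $x\mapsto D^ku(x,0)$ extends smoothly across $x=0$. By Borel's lemma, there is a smooth map $H:Q\to\R^d$ such that $u-H$ is flat at $(x,0)$ for all $x\ne0$. Then $Y_{-T}\circ H\circ f-H$ is flat along $\{v=0\}$, including at $x=0$ by continuity.

We finish with Sternberg's argument~\cite{Sternberg}. Let $Q_n=\bigcap_{j=0}^nf^{-j}Q$ and define $H_n=Y_{-nT}\circ H\circ f^n$ on $Q_n$. The set $f^nQ_n$ lies within $2^{-n}r$ of $\{v=0\}$. For large $n$, the set $f^n(Q_n\setminus Q_{n+1})$ lies in a fixed compact subset of $\Omega$. Derivatives of a given order of $f^n$ and $Y_{-nT}$ grow at most exponentially. So flatness gives, for every $k$,
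\[
|D^k(H_{n+1}-H_n)|\le C_k2^{-n}\ \text{on $Q_{n+1}$},\qquad |D^k(u-H_n)|\le C_k2^{-n}\ \text{on $Q_n\setminus Q_{n+1}$}.
\]
Summing, $|D^k(u-H_n)|=O(2^{-n})$ on $Q_n\setminus\{x=0\}$. Each $Q_n$ is a neighborhood of $\{x=0\}$ in $Q$. Hence all derivatives of $u$ extend continuously across $\{x=0\}$, as required.
\end{proof}

\section{Regularity of the stable foliation}\label{sec:fol}

In this section, we show that smoothness of $E^s$ on the basin is decided at a single closed orbit. For bootstrap results of this kind in other settings, see~\cite{HK,XZ}.

Let $f=X_T$, where $T$ is twice the period of $\gamma$, and let $0<\mu<1<\lambda$ be the multipliers of $f$ at $p$. Choose a cross-section with coordinates $(x,y)$ whose axes are the strong unstable and stable curves of $p$, with $f$ linear on each axis. Extend these to flow box coordinates $(x,s,y)$ with $G=\partial_s$. Then $y\circ f=m(x)y+O(y^2)$ with $m(0)=\mu$. Multiplying $y$ by $\prod_{n\ge1}\mu/m(\lambda^{-n}x)$ makes $m$ constant. Writing $z=(x,s)$ and $Lz=(\lambda x,s)$, we arrive at
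\begin{equation}\label{eq:nf}
f(z,y)=\big(Lz+yA(x,y),\ \mu y(1+yA_0(x,y))\big),
\end{equation}
where $A$ and $A_0$ are smooth and $A(0,y)=0$. The plane $\{y=0\}$ lies in $W$. The line $\{z=0\}$ lies in $W^s_p$, and $y$ is an affine parameter on it.

Define the slope $e(x)\in\R^2$ by $E^s_{(z,0)}=\R\,(e(x),1)$. Invariance of $E^s$ reads
\begin{equation}\label{eq:e}
\mu\,e(\lambda x)=Le(x)+A(x,0).
\end{equation}

\begin{theorem}\label{th:boot}
Let $k$ be an integer with $\lambda^{k-1}\mu>1$. If $e$ is $C^k$ near $0$, then $E^s$ is smooth on all of $\cB$.
\end{theorem}

\begin{proof}
Differentiating~\eqref{eq:e} $k$ times and iterating gives
\begin{equation}\label{eq:series}
e^{(k)}(x)=\sum_{n\ge1}(\lambda^k\mu)^{-n}L^{n-1}\,\partial_x^kA(\lambda^{-n}x,0).
\end{equation}
The series converges in $C^\infty$. So $e$ is smooth, and by invariance $E^s$ is smooth along $W$. Apply Theorem~\ref{th:reg} to $u(w)=E^s_w$, where $Y_t$ is the flow induced on the projectivised tangent bundle. By~\eqref{eq:affine}, $u(X_t\iota_w(\eta))$ is the line spanned by $\iota'_{X_tw}(\theta_t(w)\eta)$, so~\eqref{eq:leaf} holds.
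\end{proof}

\begin{proposition}\label{p:generic}
Let $\cU$ be an open set of smooth vector fields with a common trapping region whose maximal invariant sets are admissible attractors. The vector fields for which $E^s$ is not smooth form a $C^\infty$-open and dense subset of $\cU$.
\end{proposition}

\begin{proof}
Suppose that $G_j\to G$ and that each $G_j$ has a smooth stable bundle. The coordinates~\eqref{eq:nf} at the continuations of $p$ can be chosen to converge in $C^\infty$, and then $e_j\to e$ uniformly. By~\eqref{eq:series}, $e_j$ is bounded in $C^\infty$. So $e$ is smooth, and openness follows from Theorem~\ref{th:boot}.

Now suppose that $E^s$ is smooth for $G$. Take homoclinic points $q_1,q_2$ on the $x$-axis, lying on different orbits. Take a small ball centered on the forward orbit of $q_1$, away from $\gamma$ and from the orbit of $q_2$. Replace $G$ by $(1+\phi)G$, where $\phi$ is small, is supported in the ball, vanishes on the orbit of $q_1$, and satisfies $\int_0^\infty d\phi(DX_t\xi)\,dt\ne0$ for $\xi$ spanning $E^s_{q_1}$. For large $t$, this adds a nonzero multiple of $G$ to $DX_t\xi$. So the slope changes at $q_1$, whereas~\eqref{eq:nf} and the slope at $q_2$ are unchanged.

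The difference $d$ of the two slopes satisfies $\mu\,d(\lambda x)=Ld(x)$. If $d$ were smooth, each of its components would be a multiple of a power of $x$. This is impossible, since $d$ vanishes at $q_2$ but not at $q_1$.
\end{proof}

\section{Rigidity and flexibility}\label{sec:rigid}

In this section, we prove the main theorem. Tildes denote objects associated with a second smooth flow on a closed $3$-manifold. A \emph{conjugacy} is a homeomorphism $h:\Lambda\to\tilde\Lambda$ with $h\circ X_t=\tilde X_t\circ h$ for all $t$.

\begin{theorem}\label{th:main}
Let $\Lambda$ be admissible, and let $h$ be a conjugacy onto a singular hyperbolic attractor $\tilde\Lambda$ with $C^1$ stable bundle.
\begin{itemize}
\item[(a)] The attractor $\tilde\Lambda$ is admissible, $h$ is smooth on the unstable manifold of every closed orbit, and $\tilde E^s$ is smooth if and only if $E^s$ is smooth.
\item[(b)] If $E^s$ is not smooth, then $h$ extends to a smooth diffeomorphism $H:\cB\to\tilde\cB$ with $H\circ X_t=\tilde X_t\circ H$.
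\item[(c)] If $E^s$ is smooth, then there are vector fields arbitrarily $C^\infty$-close to $G$, with the same stable bundle near $\Lambda$, whose attractors are conjugate to $\Lambda$ but not by any $C^1$ diffeomorphism conjugating the flows on neighborhoods.
\end{itemize}
\end{theorem}

\subsection{The unstable direction}

Put $\tilde p=hp$ and $\tilde\gamma=h\gamma$. Local strong unstable curves lie in the attractor and are characterised by their backward orbits. So $h$ maps $W$ homeomorphically onto $\tilde W$. It preserves the \emph{phase} $\varphi:W\to\R/T_0\Z$, where $T_0$ is the period of $\gamma$. This is the smooth function defined by requiring $w$ to be backward asymptotic to $X_{\varphi(w)}p$.

\begin{lemma}\label{lem:leaves}
Let $w\in\Lambda^*$ and let $\pi$ be a stable projection defined near $w$. There is a stable projection $\tilde\pi$ such that $h\circ\pi=\tilde\pi\circ h$ near $w$ in $\Lambda$. Moreover, $\tilde\Lambda$ is admissible.
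\end{lemma}

\begin{proof}
By compactness, there exists $\eps>0$ such that two points of $\tilde\Lambda$ at distance exactly $1$ along a leaf are at least $\eps$ apart. For $v\in\Lambda$ near $w$, the distance between $\tilde X_thv$ and $\tilde X_th\pi v$ tends to zero uniformly. So it is less than $\eps$ for $t\ge t_0$, with $t_0$ independent of $v$.

Suppose that $v\in W^s(\gamma)$. Then $hv$ and $h\pi v$ are asymptotic to the same point of $\tilde\gamma$, so they lie on one leaf. Their distance along the leaf at time $t$ is continuous, tends to zero, and differs from $1$ for $t\ge t_0$. Hence it is less than $1$ at time $t_0$. Such points $v$ are dense in $\Lambda$ by Lemma~\ref{lem:Omega}(b). Therefore $h\pi v=\tilde\iota_{hv}(\eta(v))$ for all $v\in\Lambda$ near $w$, with $\eta$ bounded. Since the curves $\tilde\iota$ are injective, $\eta$ is continuous, and the first statement follows.

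In particular, $\tilde W^{cs}_{hw}$ contains $h(W\cap W^{cs}_w)$, which is dense in $\tilde\Lambda$. Also $h$ maps equilibria to equilibria, so $\tilde\Lambda$ is admissible.
\end{proof}

The next proof uses the matching function method of~\cite{GRH}; compare~\cite{GuShi}. The idea of deriving nondegeneracy from the long passage near the equilibrium comes from~\cite{AMV,LMP}.

\begin{lemma}\label{lem:unstable}
The map $h:W\to\tilde W$ is a smooth diffeomorphism, and $\tilde\lambda=\lambda$. After rescaling $\tilde x$, we have $h(z,0)=(z,0)$ in the coordinates~\eqref{eq:nf}.
\end{lemma}

\begin{proof}
Take an arc in $W$ that crosses the stable manifold of an equilibrium transversally at a point $w$. For $v$ tending to $w$ along one side of the arc, there is a continuous function $t(v)\to\infty$ such that $X_{t(v)}v$ converges to a point $q$ on a separatrix. Let $\pi$ be a stable projection on a neighborhood $V$ of $q$, and put $\Theta=\varphi\circ\pi-\varphi$ on $W\cap V$. Then
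\[
\Theta(X_{t(v)}v)=\varphi(\pi X_{t(v)}v)-\varphi(v)-t(v).
\]
The first two terms converge as $v\to w$, while the third winds around the circle. So $d\Theta\ne0$ at some point.

Near this point, Lemma~\ref{lem:leaves} gives $\Theta=\tilde\Theta\circ h$, where $\tilde\Theta=\tilde\varphi\circ\tilde\pi-\tilde\varphi$. Both $\Theta$ and $\tilde\Theta$ are $C^1$ and locally constant on orbits. In flow box coordinates with the phase as time, $h(x,s)=(\kappa(x),s)$, and $\kappa^{-1}=\Theta^{-1}\circ\tilde\Theta$ is $C^1$. Being injective, $\kappa^{-1}$ has nonzero derivative somewhere. Thus $h$ is a $C^1$ diffeomorphism on a nonempty open invariant subset of $W$.

This subset meets $W^s_p$ by Lemma~\ref{lem:Omega}(b). By Lemma~\ref{lem:leaves}, $h|_W$ is therefore a $C^1$ diffeomorphism near $p$. In the coordinates~\eqref{eq:nf}, we now have $\kappa(\lambda x)=\tilde\lambda\kappa(x)$ with $\kappa'(0)\ne0$. Hence $\tilde\lambda=\lambda$ and $\kappa$ is linear. Smoothness on all of $W$ follows by equivariance.
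\end{proof}

\subsection{The stable direction}

We compare $h$ on $\{y=0\}$ with $h$ on nearby sheets of $W$. To first order, the difference is given by the slopes of the stable leaves, but it also has to be smooth. Related asymptotics along homoclinic orbits are used in~\cite{GLRH}.

\begin{lemma}\label{lem:stable}
The bundle $\tilde E^s$ is smooth if and only if $E^s$ is smooth. If they are not smooth, then $h$ is affine on $W\cap W^s_p$.
\end{lemma}

\begin{proof}
Let $q=(0,\eta)\in W$ with $\eta\ne0$ small. Then $hq=(0,\tilde\eta)$ with $\tilde\eta\ne0$. By the inclination lemma, for large $n$ the sheet $\Gamma_n$ of $W$ through $f^nq$ is a graph $y=y_n(x)$ over a fixed interval $I=[-r,r]$, with $y_n\to0$ in $C^\infty$ and exponentially in $C^0$. In the coordinate $z$, the map $f$ from $\Gamma_n$ to $\Gamma_{n+1}$ is
\[
z\mapsto Lz+b_n(x),\qquad b_n(x)=y_n(x)A(x,y_n(x)).
\]
Let $\psi_n:I\to I$ be the inverse of its first component. These maps are as in Lemma~\ref{lem:1D}, and
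\[
y_{n+1}=\big[\mu y_n\big(1+y_nA_0(\cdot,y_n)\big)\big]\circ\psi_n.
\]
Since $y_n(0)=\mu^n\eta$ and $\sum_n\|y_n\|_{C^0}<\infty$, iterating this relation shows that $\mu^{-n}y_n\to\eta$ uniformly. By Lemma~\ref{lem:1D}(b), $\mu^{-n}y_n$ is bounded in $C^\infty$, and hence so is $\mu^{-n}b_n$. The same holds for the second flow, over a slightly larger interval.

The map $h:\Gamma_n\to\tilde\Gamma_n$ has the form $z\mapsto z+g_n(x)$, with $g_n=(g_n^1,g_n^2)$. By Lemma~\ref{lem:unstable} and continuity of $h$, the maps $g_n$ are smooth and tend to zero uniformly. Equivariance gives
\begin{equation}\label{eq:g}
g_{n+1}=\big[Lg_n+\tilde b_n\circ(\mathrm{id}+g_n^1)-b_n\big]\circ\psi_n.
\end{equation}
By Lemma~\ref{lem:1D}(a), $g_n$ is bounded in $C^\infty$.

The stable projection from $\Gamma_n$ to $\{y=0\}$ is $z\mapsto z-\mu^n(\eta e(x)+o(1))$. So by Lemma~\ref{lem:leaves},
\begin{equation}\label{eq:key}
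g_n=\tilde\mu^n\big(\tilde\eta\,\tilde e+o(1)\big)-\mu^n\big(\eta\,e+o(1)\big)
\end{equation}
uniformly on $I$. Put $\nu=\max\{\mu,\tilde\mu\}$. Then $\nu^{-n}g_n$ is uniformly bounded. By~\eqref{eq:g}, it satisfies an affine recurrence whose coefficients are bounded in $C^\infty$. By Lemma~\ref{lem:1D}(b), \emph{the limit of $\nu^{-n}g_n$ is smooth}.

Suppose that $\tilde E^s$ is smooth. Then we can choose $\tilde z$ to be constant on stable leaves. The terms with tildes in~\eqref{eq:g} and~\eqref{eq:key} vanish identically, so the argument applies with $\nu=\mu$. The limit is $-\eta e$, and $E^s$ is smooth by Theorem~\ref{th:boot}. The converse holds by symmetry.

Suppose that neither bundle is smooth. By Theorem~\ref{th:boot}, neither $e$ nor $\tilde e$ is smooth on $I$. The limit is $-\eta e$ if $\mu>\tilde\mu$ and $\tilde\eta\tilde e$ if $\mu<\tilde\mu$. So $\mu=\tilde\mu$, and $(\tilde\eta/\eta)\tilde e-e$ is smooth. This can hold for only one value of $\tilde\eta/\eta$, which is therefore independent of $q$. Thus $h$ is linear on $W\cap W^s_p$ near $p$, and hence everywhere by~\eqref{eq:affine}.
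\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Since $\gamma$ was arbitrary, part (a) follows from Lemmas~\ref{lem:leaves}--\ref{lem:stable}.

\vspace{1ex}\noindent(b)
Take three points of $W$ on one stable leaf. By Lemma~\ref{lem:Omega}(b), we can move the first slightly within $W$ so that it lies in $W^s(\gamma)$. We move the other two with it, using stable projections. By Lemma~\ref{lem:stable} and equivariance, $h$ preserves the affine ratio of the new triple. By Lemma~\ref{lem:leaves} and continuity, it preserves the ratio of the original triple.

Hence for each $w\in W$ there is a unique affine bijection $W^s_w\to\tilde W^s_{hw}$ that agrees with $h$ on $W\cap W^s_w$. These maps define an equivariant bijection $H:\Omega\to\tilde\Omega$, whose inverse is obtained in the same way from $h^{-1}$. Locally, $H$ is determined by the values of $h$ on two disks in $W$, so it is continuous. As $W$ is dense in $\Lambda$, we have $H=h$ on $\Lambda^*$. Set $H=h$ at the equilibria.

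We have $H(\iota_w(\eta))=\tilde\iota_{Hw}(j(w)\eta)$ with $|j|$ continuous on $\Omega$. Therefore
\[
H(X_t\iota_w(\eta))=\tilde\iota_{\tilde X_tHw}\big(\tilde\theta_t(Hw)\,j(w)\,\eta\big),
\]
and~\eqref{eq:leaf} holds. By Theorem~\ref{th:reg}, $H$ extends smoothly to $\cB$. The extension is equivariant and maps $\Lambda$ to $\tilde\Lambda$, so it maps $\cB$ into $\tilde\cB$. The same applies to $H^{-1}$. The two extensions are mutually inverse on dense sets, and hence everywhere.

\vspace{1ex}\noindent(c)
Let $V$ be a smooth unit section of $E^s$ near $p$. Let $\phi$ be a smooth function, supported near $p$, that vanishes on $\gamma$ and has $\int_\gamma V\phi\,dt\ne0$. Let $X^\eps_t$ be the flow of $G+\eps\phi V$. The curve $t\mapsto X_{-t}X^\eps_tw$ is tangent to $E^s$, so $X^\eps_tw\in W^s_{X_tw}$. For small $\eps$, the maximal invariant set $\Lambda^\eps$ near $\Lambda$ is thus a singular hyperbolic attracting set with stable bundle $E^s$.

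For $0\le t\le1$, the maps $X^\eps_tX_{-t}$ and $X_tX^\eps_{-t}$ move points by $O(\eps)$ along leaves. Both flows contract the leaves exponentially. Hence the limits
\[
h_\eps=\lim_{t\to\infty}X^\eps_tX_{-t}:\Lambda\to\Lambda^\eps,\qquad h_\eps'=\lim_{t\to\infty}X_tX^\eps_{-t}:\Lambda^\eps\to\Lambda
\]
exist uniformly, are equivariant, and move points by $O(\eps)$ along leaves. Each of their two compositions commutes with a flow that contracts the leaves, so it is the identity. Thus $h_\eps$ is a conjugacy, and in particular $\Lambda^\eps$ is transitive.

The orbit $\gamma$ persists, and its stable multiplier is multiplied by $\exp(\eps\int_\gamma V\phi\,dt)$. For all but countably many $\eps$, the result is not a multiplier of any closed orbit in $\Lambda$. This rules out a $C^1$ conjugacy.
\end{proof}

\section{The Lorenz equations}\label{sec:lorenz}

We now specialise to Lorenz attractors. We first show that the periods determine the conjugacy class, and then turn to the family~\eqref{eq:lorenz}.

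\subsection{Periods of closed orbits}

Two Lorenz attractors have the \emph{same marked periods} if their interval maps are conjugate by an increasing homeomorphism $\kappa$, and corresponding closed orbits of the flows have equal periods.

\begin{proposition}\label{p:livsic}
Lorenz attractors with $C^1$ stable bundles and the same marked periods are conjugate.
\end{proposition}

\begin{proof}
Points of $\Lambda\cap\Sigma$ correspond to maximal backward orbits of $\bar F$, so $\kappa$ lifts to a homeomorphism $\hat\kappa:\Lambda\cap\Sigma\to\tilde\Lambda\cap\tilde\Sigma$ conjugating the return maps~\cite{Williams}. Let $\tau$ be the return time. There is a continuous function $v$ such that $X_{v(w)}w\in W^s_{\Pi w}$. Then $\tau+v\circ F-v=r\circ\Pi$, where $r$ is $C^1$ on $[-1,1]\setminus\{0\}$. Put $\phi=r-\tilde r\circ\kappa$, and write $\phi_n$ for its Birkhoff sums. These vanish around periodic orbits.

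Fix a periodic point $x_0$ of period $N$, and let $\psi_0$ be the inverse branch of $\bar F^N$ fixing $x_0$. By Definition~\ref{def:lorenz}, near each $x\in(-1,1)$ there is an inverse branch $\psi$ of some $\bar F^m$ with values near $x_0$. The series
\[
u_\psi=\phi_m\circ\psi+\sum_{j\ge1}\phi_N\circ\psi_0^j\circ\psi
\]
converges uniformly near $x$, because $\phi_N(x_0)=0$, the functions $r,\tilde r$ are $C^1$, and both interval maps are expanding.

If $x=x_0$, then the $j$th partial sum vanishes at the fixed point of $\psi_0^j\circ\psi$, and these fixed points tend to $x_0$. So $u_\psi(x_0)=0$ for every $\psi$. It follows that $u_\psi(x)=-\phi_n(x)$ whenever $\bar F^nx=x_0$. Such points are dense, so the $u_\psi$ define a single continuous function $u$ on $(-1,1)$ with $u\circ\bar F-u=\phi$. This equation extends $u$ continuously to $\pm1$.

The continuous function $s=u\circ\Pi-v+\tilde v\circ\hat\kappa$ satisfies $\tau-\tilde\tau\circ\hat\kappa=s\circ F-s$. Hence $h(X_tw)=\tilde X_{t+s(w)}\hat\kappa w$ defines an equivariant homeomorphism $\Lambda^*\to\tilde\Lambda^*$. A point of $\Lambda$ is close to the equilibrium exactly when the times to its previous and next visits to $\Sigma$ are both large or infinite. Since $s$ is bounded, $h$ extends to a homeomorphism $\Lambda\to\tilde\Lambda$.
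\end{proof}

\subsection{Resonances at the origin}

By Tucker~\cite{Tucker} (see also~\cite[Section~2]{LMP}), the classical equations have a Lorenz attractor, and by~\cite{AM17} its stable bundle is $C^1$. Both properties are robust, so Proposition~\ref{p:generic} applies to a neighborhood of the classical vector field. To work on a closed manifold, we cut off the vector field outside a large ball. This is harmless, since the flow of~\eqref{eq:lorenz} is complete and so a conjugacy near the attractors extends to the basins in $\R^3$.

The eigenvalues at the origin are $-b<-\beta<0<a$, where
\begin{equation}\label{eq:ab}
b-a=\sigma+1,\qquad ab=\sigma(\rho-1).
\end{equation}
Let $\cP$ be an open neighborhood of $(10,28,\frac83)$ on which all of these properties hold and $2\sigma>\beta$.

\begin{theorem}\label{th:lorenz}
The set $\cP_0$ of parameters for which the stable bundle of~\eqref{eq:lorenz} is not smooth is open and dense in $\cP$.
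\end{theorem}

\begin{proof}
Openness follows from Proposition~\ref{p:generic}. By~\eqref{eq:ab}, we may use $(a,b,\beta)$ as coordinates on $\cP$. The union of the planes
\begin{equation}\label{eq:res}
b=ka-(m-1)\beta,\qquad k\ge3\text{ odd},\quad m\ge2,
\end{equation}
is dense. So it suffices to show that $E^s$ is not smooth at the origin for a dense set of parameters in each plane. Fix $k$ and $m$. Assume that~\eqref{eq:res} holds, that $\beta/a$ is irrational, and that $E^s$ is smooth near the origin.

\vspace{1ex}\noindent\emph{Step 1: a formal obstruction.}
Let $\cD=aU\partial_U-\beta V\partial_V$ act on formal power series. It multiplies $U^iV^j$ by $n=n_{ij}=ia-j\beta$. For $i+j\ge2$, this number is not an eigenvalue of $DG(0)$. So $\cD\mathbf x=G(\mathbf x)$ has a formal solution $\mathbf x=(x_1,x_2,x_3)$ without constant term, with $x=x_1=U+\cdots$ and $w=\sigma x_3=V+\cdots$.

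Compose the Taylor series of a smooth nonvanishing section of $E^s$ with $\mathbf x$. By invariance, the resulting series $\mathbf v$ satisfies $\cD\mathbf v-DG(\mathbf x)\mathbf v=\alpha\mathbf v$, where $\alpha$ is a scalar series with constant term $b$. Since $\beta/a$ is irrational, we can solve $\cD\phi=\alpha-b$. Replacing $\mathbf v$ by $e^{-\phi}\mathbf v$ gives $(\cD-b)\mathbf v=DG(\mathbf x)\mathbf v$. Put $\xi=v_1$ and $\omega=\sigma v_3$, normalised so that $\xi_{00}=1$. Note that $\omega_{00}=0$.

Eliminating $x_2$ from~\eqref{eq:lorenz} yields
\[
(\cD-a)(\cD+b)x=-xw,\qquad(\cD+\beta)w=(\sigma+\tfrac12\cD)x^2.
\]
These equations and their linearisations give, for the coefficients of $U^iV^j$,
\begin{align*}
(n-a)(n+b)\,x_{ij}&=-[xw]_{ij}, & (n+\beta)\,w_{ij}&=(\sigma+\tfrac n2)[x^2]_{ij},\\
n(a+b-n)\,\xi_{ij}&=[w\xi+x\omega]_{ij}, & (n-b+\beta)\,\omega_{ij}&=(2\sigma+n-b)[x\xi]_{ij}.
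\end{align*}
From now on, $i\le k$ and $j\le m$. The factors on the left vanish only for the prescribed coefficients $x_{10}$, $w_{01}$, $\xi_{00}$, and for $\omega_{km}$. So all coefficients except $\omega_{km}$ are determined recursively as rational functions of $(a,\beta)$. Only odd $i$ occur in $x$ and $\omega$, and only even $i$ in $w$ and $\xi$. Also $w_{0j}=0$ for $j\ne1$. Since $2\sigma\ne\beta$, the equation for $\omega_{km}$ forces the rational function
\[
\mathcal R(a,\beta)=[x\xi]_{km}
\]
to vanish at our parameter. It remains to show that $\mathcal R$ is not identically zero.

\vspace{1ex}\noindent\emph{Step 2: $\mathcal R$ has a pole.}
We evaluate $\mathcal R$ outside the physical range, at $a=1$ and $\beta=-2+\eps$ with $\eps\to0$. In the limit, $n_{ij}=i+2j$ and $b=k+2m-2$. Among coefficients of the correct parity, exactly two further factors on the left tend to zero. These are $n+\beta=\eps$ for $w_{20}$, and $a+b-n=\eps$ for $\xi_{k-1,m}$. In particular, $w_{20}=(b-1)/\eps$ has a simple pole. By induction on $i+j$,
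\[
x_{ij},\ \omega_{ij}=O(\eps^{-(i-1)/2}),\qquad \xi_{ij}=O(\eps^{-i/2}),\qquad w_{ij}=O(\eps^{1-i/2})\ \ (i\ge2),
\]
with the exceptions of $w_{20}$, $\xi_{k-1,m}$ and $\omega_{km}$. Consequently
\[
[w\xi+x\omega]_{ij}=\xi_{i,j-1}+w_{20}\,\xi_{i-2,j}+O(\eps^{1-i/2}),
\]
where coefficients with a negative index are zero. For even $i$ and $(i,j)\ne(0,0),(k-1,m)$, the limit $c_{ij}=\lim_{\eps\to0}w_{20}^{-i/2}\xi_{ij}$ therefore exists and satisfies
\[
(i+2j)(k+2m-1-i-2j)\,c_{ij}=c_{i,j-1}+c_{i-2,j},\qquad c_{00}=1.
\]
The factor on the left is positive, so all these $c_{ij}$ are positive. The equation for $\xi_{k-1,m}$ now shows that it has a pole of order exactly $(k+1)/2$. Every other term in $[x\xi]_{km}$ is $O(\eps^{-(k-1)/2})$. Hence $\mathcal R\not\equiv0$.
\end{proof}

\begin{corollary}\label{cor:lorenz}
Let $\Lambda$ be the attractor of~\eqref{eq:lorenz} for parameters in the open and dense set $\cP_0$. Let $\tilde\Lambda$ be any Lorenz attractor of a smooth flow, with $C^1$ stable bundle, that has the same marked periods as $\Lambda$. Then the two flows are smoothly conjugate on their basins. If $\tilde\Lambda$ is also given by~\eqref{eq:lorenz} with parameters in $\cP$, then the parameters coincide.
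\end{corollary}

\begin{proof}
The first statement follows from Propositions~\ref{p:min} and~\ref{p:livsic} and Theorem~\ref{th:main}(b). The conjugacy is smooth at the origin, so it preserves $a$, $b$ and $\beta$. These determine $\sigma$ and $\rho$ by~\eqref{eq:ab}.
\end{proof}

\begin{remark}
By Theorem~\ref{th:main}(a), for parameters in $\cP_0$ the Lorenz attractor is not conjugate to any geometric model with a smooth stable foliation. The classical parameters satisfy none of the relations~\eqref{eq:res}, and we do not know whether they lie in $\cP_0$. By Theorem~\ref{th:boot}, this is a question about the slope $e$ at any one closed orbit.
\end{remark}

\end{document}
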